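\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mM}{\mathbb{M}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{Ricci curvature and the comparison of two balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete $n$-dimensional manifold with $\Ric\geq (n-1)k$.
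We show that a ball in $M$ from which a second ball has been removed has at
most the volume of the corresponding set in the space form of curvature $k$.
For $r\leq s$, and $r+s\leq\pi/\sqrt k$ if $k>0$, the same is true for the area
of the part of a sphere of radius $r$ which lies outside a ball of radius $s$.
Thus Toponogov's theorem survives in measure under a Ricci bound. Previous
estimates of this kind needed a bound on the sectional curvature. The volume
inequality with one removed ball characterizes the Ricci bound, and the one with
two removed balls characterizes the sectional curvature bound. As an application
we obtain the optimal form of Bishop's theorem in the presence of a short loop
of infinite order.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and Results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

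Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of
dimension $n\geq2$. We write $d_p$ for the distance from $p\in M$ and $B(p,r)$
for the open ball. By $S(p,r)$ we mean the set of points at distance $r$ from $p$
which are not in the cut locus of $p$. For $k\in\mR$ let $\mM$ be the simply
connected $n$-dimensional space form of curvature $k$, and let $\pi_k$ be its
diameter, so $\pi_k=\pi/\sqrt k$ for $k>0$ and $\pi_k=\infty$ otherwise. Objects
in $\mM$ carry a bar.

Bishop's theorem \cite{BC} says that the condition $\Ric\geq(n-1)k$ implies
\[
\area S(p,r)\leq\area S(\bar p,r),\qquad \vol B(p,r)\leq \vol B(\bar p,r).
\]
It concerns a single distance function. The relation between two distance
functions is the subject of Toponogov's theorem, which needs the stronger
condition $\sec\geq k$. Under that condition the two theorems can be combined.
Let $q_i=\exp_p(w_i)$ with $|w_i|=d(p,q_i)$, identify $T_pM$ isometrically with
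$T_{\bar p}\mM$, and set $\bar q_i=\exp_{\bar p}(w_i)$. Then
\begin{equation}\label{cheese}
\vol\Bigl(B(p,r)\setminus\bigcup_{i=1}^N B(q_i,s_i)\Bigr)\leq
\vol\Bigl(B(\bar p,r)\setminus\bigcup_{i=1}^N B(\bar q_i,s_i)\Bigr).
\end{equation}
This is the ``Swiss cheese'' comparison of Grove and Petersen \cite{GP}.

Since \eqref{cheese} is a statement about volumes, one may ask for which numbers
$N$ of holes it remains true under a Ricci bound. In the same way one may ask for
which numbers of balls a Ricci bound controls the volume of their union in terms
of the distances between the centers. The second question is a curved version of
the Kneser--Poulsen problem, for which we refer to \cite{BeCo}. The closest
results known to us are the following.
\begin{itemize}
\item
In 1981, Cheeger and Yau \cite{CY} bounded the heat kernel of $M$ from below by
the heat kernel $H_t$ of $\mM$. Together with the Laplacian comparison theorem
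this bounds $\int_M H_t(d_p)f(d_q)\,dv$ by its value on $\mM$, for non-decreasing
$f\geq0$. This is an average of the inequalities \eqref{cheese} with $N=1$.
\item
In 1990, Abresch and Gromoll \cite{AG} found a substitute for Toponogov's theorem
which applies to thin triangles.
\item
In 1996, Colding \cite{Co} proved an approximate $L^2$-version of Toponogov's
theorem for manifolds with $\Ric\geq n-1$ whose volume is almost maximal.
\item
Between 2010 and 2012, Csik\'os and Kunszenti-Kov\'acs \cite{CK} and Csik\'os and
Horv\'ath \cite{CH11,CH12} studied manifolds on which the volume of an
intersection of balls depends only on the radii and on the distances of the
centers. This leads to space forms for three balls, and to harmonic manifolds for
two balls.
\end{itemize}

In the next two theorems we assume $\Ric\geq(n-1)k$, and we fix $p,q\in M$ and
$\bar p,\bar q\in\mM$ with
\begin{equation}\label{centers}
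d(p,q)\leq \ell:=d(\bar p,\bar q),\qquad 0<\ell<\pi_k .
\end{equation}
The first theorem settles the case of one hole.

\begin{theorem}\label{thm.vol}
For all $r,s\in(0,\pi_k)$ we have
\[
\vol\bigl(B(p,r)\setminus B(q,s)\bigr)\leq
\vol\bigl(B(\bar p,r)\setminus B(\bar q,s)\bigr).
\]
If equality holds and $r,s,\ell$ are the sides of a non-degenerate triangle in
$\mM$, then $d(p,q)=\ell$ and $g$ has constant curvature $k$ on
$B(p,r)\setminus B(q,s)$.
\end{theorem}

The second theorem is finer, as it holds sphere by sphere. We set
\[
A(r,s):=\area\{x\in S(p,r)\mid d_q(x)>s\},\quad
A^*(r,s):=\area\{x\in S(q,s)\mid d_p(x)<r\}.
\]

\begin{theorem}\label{thm.area}
For all $0<r\leq s$ with $r+s\leq\pi_k$ we have
\begin{equation}\label{area1}
A(r,s)\leq\bar A(r,s).
\end{equation}
For almost all such $(r,s)$ we even have
\begin{equation}\label{area2}
|A^*(r,s)-\bar A^*(r,s)|\leq \bar A(r,s)-A(r,s).
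\end{equation}
\end{theorem}

If $\sec\geq k$, then Toponogov's theorem confines the directions of the points
counted by $A$ to a spherical cap. Under a Ricci bound there is no such
confinement. Inequality~\eqref{area1} says that the resulting bound for the area
is true nevertheless. No assumption on the volume of $M$ is made, and there is no
error term.

The next result completes the answer to the first question. It refers to all
configurations in \eqref{cheese} for which the radii and the distances
$d(p,q_i)$ lie in $(0,\pi_k)$.

\begin{theorem}\label{thm.char}
Inequality~\eqref{cheese} holds for all configurations with $N=1$ if and only if
$\Ric\geq(n-1)k$. It holds for all configurations with $N=2$ if and only if
$\sec\geq k$.
\end{theorem}

As for the second question, Corollary~\ref{cor.union} gives the comparison for
the union of two balls, and Appendix~\ref{app.three} shows that it fails for
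three balls in every dimension $n\geq4$. In Corollary~\ref{cor.loop} we deduce
that balls centered on a short loop of infinite order are no larger than the
balls in a flat or hyperbolic cylinder.

We have not found the two questions recorded as conjectures, and we know of no
earlier answer to them. The proof of Theorem~\ref{thm.vol} is elementary, and the
main new argument is the one for Theorem~\ref{thm.area}. Two points are not
settled here. We do not know whether \eqref{area1} holds for $r>s$ or for
$r+s>\pi_k$, and we do not know whether the comparison for unions of three balls
holds in dimension $3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Notation and model spaces}

Let $\sn$ be the solution of $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and
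let $\omega_{n-1}$ be the volume of the unit sphere $S^{n-1}$. On $(0,\pi_k)$ we
define
\[
a(t):=\omega_{n-1}\sn(t)^{n-1},\quad b(t):=\int_0^t a,\quad
h(t):=\frac{a'(t)}{a(t)},\quad \md(t):=\int_0^t\sn .
\]
Thus $a$ is the area of a sphere in $\mM$, $b$ is the volume of a ball, and $h$
is the mean curvature of a sphere. The addition formulas give
\begin{equation}\label{hsum}
h(r)\pm h(s)=(n-1)\frac{\sn(s\pm r)}{\sn(r)\sn(s)} .
\end{equation}
If $\bar c$ is a unit speed geodesic in $\mM$ and $\bar x\in\mM$, then the law of
cosines says that
\begin{equation}\label{cosines}
f(t):=\md\bigl(d(\bar x,\bar c(t))\bigr)\quad\text{satisfies}\quad f''+kf=1 .
\end{equation}

For points as in \eqref{centers} we set
\[
V(r,s):=\vol\bigl(B(p,r)\setminus B(q,s)\bigr),
\]
and $\bar V$ denotes the same function for $\bar p,\bar q$. We write
$x_+=\max(x,0)$, and the subscripts $r$ and $s$ on a function of two variables
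denote partial derivatives.

\subsection{Strategy of proof}

The two comparison theorems are proved by different methods.
\begin{itemize}
\item
For volumes we deform $B(q,s)$ into $B(p,r)$ through balls whose centers move
along a geodesic, and we estimate the volume which is swept out. In $\mM$ the
radii can be chosen so that no point is swept twice. This is done in
Section~\ref{sec.vol}. Volumes swept by moving balls are classical in the theory
of tubes \cite{Ho,JS} and in work on the Kneser--Poulsen problem \cite{Cs}.
\item
For areas we add the Laplacian comparison inequalities for $d_p$ and $d_q$. The
test functions are chosen so that the unknown angle between $\nabla d_p$ and
$\nabla d_q$ cancels. What remains is a hyperbolic differential inequality for
$V$, which is an equation for $\bar V$. In Section~\ref{sec.area} we show that it
propagates the sign of the derivatives of $V-\bar V$. The equation for $\bar V$ is
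a relative of \'Asgeirsson's mean value theorem \cite{As}. Maximum principles for
hyperbolic operators in two variables, in a smooth setting, can be found in
\cite[Chapter~4]{PW}.
\end{itemize}

\subsection{Comparison for one distance function}

From here until the end of Section~\ref{sec.concl.area} we assume
$\Ric\geq(n-1)k$. For a unit vector $v\in T_pM$ let $\cut(v)$ be the distance to
the cut point, and let $j(t,v)\,dt\,dv$ be the volume element in polar
coordinates. We use the following form of Bishop's theorem, see \cite{BC} or
\cite[Section~III.4]{Ch}. We have $\cut(v)\leq\pi_k$, and
\begin{equation}\label{bishop}
\partial_t j\leq h\,j\quad\text{for }0<t<\cut(v),\qquad
j(t,v)\leq\sn(t)^{n-1}\quad\text{for }0<t\leq\cut(v).
\end{equation}
If the second inequality is an equality at some $t<\pi_k$, then on $[0,t]$ every
normal Jacobi field which vanishes at $0$ is $\sn$ times a parallel field.

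Let $\phi\geq0$ be a Lipschitz function with compact support in
$\{0<d_p<\pi_k\}$. Along each ray we have
$(\partial_t\phi+h\phi)j\geq\partial_t(\phi j)$, and the integral of the right
hand side over $(0,\cut(v))$ is non-negative. Hence
\begin{equation}\label{laplace}
\int_M\bigl(\langle\nabla d_p,\nabla\phi\rangle+h(d_p)\phi\bigr)\,dv\geq0 ,
\end{equation}
with equality if $M=\mM$.

Distance spheres and cut loci are null sets, so polar coordinates give
\[
V(r,s)=\int_0^rA(t,s)\,dt=\int_s^\infty A^*(r,t)\,dt .
\]
By \eqref{bishop} we have $A(r,s)\leq a(r)$ and $A^*(r,s)\leq a(s)$. Thus $V$ is
locally Lipschitz, and almost everywhere
\begin{equation}\label{derivatives}
V_r=A\in[0,a(r)],\qquad V_s=-A^*,\qquad \int_0^{\pi_k}|V_s(r,s)|\,ds\leq b(r).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparing $V$ to $\bar V$}\label{sec.vol}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

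\subsection{The volume swept by a moving ball}

Let $c:[0,\ell]\to M$ be a minimizing geodesic from $q$ to $p$, of constant speed
$\lambda=d(p,q)/\ell\leq1$. We identify the tangent spaces along $c$ with $\mR^n$
by a parallel orthonormal frame in which $c'=\lambda e_1$.

\begin{lemma}\label{lem.sweep}
Let $\rho:[0,\ell]\to(0,\pi_k)$ be smooth with $\rho(0)=s$ and $\rho(\ell)=r$.
Then
\[
V(r,s)\leq I(\rho):=\int_0^\ell\int_{S^{n-1}}
\sn(\rho(t))^{n-1}\bigl(\rho'(t)+v_1\bigr)_+\,dv\,dt .
\]
\end{lemma}

\begin{proof}
Define $F:[0,\ell]\times S^{n-1}\to M$ by $F(t,v):=\exp_{c(t)}(\rho(t)v)$. Let $G$
be the closed set of all $(t,v)$ for which $\rho(t)\leq\cut(v)$ at $c(t)$ and
$\rho'(t)+\lambda v_1\geq0$.

We first show that $F(G)$ contains every $x\in B(p,r)\setminus B(q,s)$. Let $t_0$
be the largest $t$ with $d(x,c(t))\geq\rho(t)$. Then $t_0<\ell$, equality holds
at $t_0$, and $d(x,c(t))<\rho(t)$ for $t>t_0$. By the first variation formula
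\cite[Section~4.5]{BBI}, the right derivative of $t\mapsto d(x,c(t))$ at $t_0$
equals $-\lambda v_1$, where $v$ is the initial direction of a suitable
minimizing geodesic from $c(t_0)$ to $x$. Hence $-\lambda v_1\leq\rho'(t_0)$, and
$x=F(t_0,v)\in F(G)$.

The derivatives of $F$ along $S^{n-1}$ are orthogonal to the geodesic
$\tau\mapsto\exp_{c(t)}(\tau v)$, and they span a parallelepiped of volume
$j(\rho(t),v)$. The component of $\partial_tF$ along this geodesic is
$\rho'+\lambda v_1$. The area formula and \eqref{bishop} therefore give
\begin{equation}\label{chain}
V(r,s)\leq\int_G j(\rho,v)(\rho'+\lambda v_1)\,dv\,dt
\leq\int_0^\ell\int_{S^{n-1}}\sn(\rho)^{n-1}(\rho'+\lambda v_1)_+\,dv\,dt .
\end{equation}
The inner integral on the right is an even convex function of $\lambda$, so it
does not decrease when $\lambda$ is replaced by $1$.
\end{proof}

\subsection{The choice of the radii}

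\begin{proof}[Proof of Theorem~\ref{thm.vol}]
We begin with the degenerate cases.
\begin{itemize}
\item If $s\geq r+\ell$, then $V(r,s)=0$.
\item If $r+s\leq\ell$, then $V(r,s)\leq b(r)=\bar V(r,s)$.
\item If $r+s+\ell\geq2\pi_k$, then the two model balls cover $\mM$ up to a null
set, and
$V(r,s)\leq\vol(M\setminus B(q,s))\leq\int_s^{\pi_k}a=\bar V(r,s)$.
\item If $r\geq s+\ell$, we take $\rho$ affine. Then $\rho'\geq1$, and
$I(\rho)=b(r)-b(s)=\bar V(r,s)$.
\end{itemize}

In the remaining case $r,s,\ell$ are the sides of a non-degenerate triangle
$\bar p\bar q\bar z$ with $d(\bar z,\bar p)=r$ and $d(\bar z,\bar q)=s$. Let
$\bar c$ be the unit speed segment from $\bar q$ to $\bar p$, and set
\[
\rho(t):=d(\bar z,\bar c(t)).
\]
This function is smooth, takes values in $(0,\pi_k)$, and satisfies $|\rho'|<1$.
Let $\bar F$ be the map of Lemma~\ref{lem.sweep} for $\bar c$. By the computation
of the Jacobian in that lemma, $I(\rho)$ is the integral of the Jacobian of
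$\bar F$ over the set
\[
G_0:=\{(t,v)\mid\rho'(t)+v_1>0\}.
\]
Let $\bar x=\bar F(t_0,v)$ with $(t_0,v)\in G_0$. By \eqref{cosines} the function
\[
u(t):=\md\bigl(d(\bar x,\bar c(t))\bigr)-\md(\rho(t))
\]
solves $u''+ku=0$. Moreover $u(t_0)=0$ and
$u'(t_0)=-\sn(\rho(t_0))(\rho'(t_0)+v_1)<0$. Since $\ell<\pi_k$, the point $t_0$
is the only zero of $u$ in $[0,\ell]$, and $u(0)\geq0\geq u(\ell)$. It follows
that $\bar x$ determines $t_0$ and then $v$, and that $d(\bar x,\bar q)\geq s$ and
$d(\bar x,\bar p)\leq r$. Thus $\bar F$ is injective on $G_0$ and
$I(\rho)\leq\bar V(r,s)$. Lemma~\ref{lem.sweep} yields the inequality.

Assume now that equality holds in the non-degenerate case. The last inner
integral in \eqref{chain} is strictly increasing in $\lambda$ for
$\lambda>|\rho'|$, so $\lambda=1$. Next, almost every $(t,v)\in G_0$ belongs to
$G$ and satisfies $j(\rho(t),v)=\sn(\rho(t))^{n-1}$. By continuity this is true on
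all of $G_0$. The equality case of \eqref{bishop} shows that for each $t$ the
metric has the model form in polar coordinates around $c(t)$, on the open sector
of radius $\rho(t)$ with directions in $\{\rho'(t)+v_1>0\}$. So the curvature is
$k$ on $F(G_0)$. This set is dense in $F(G)$, which contains
$B(p,r)\setminus B(q,s)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparing $A$ to $\bar A$}\label{sec.area}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A wave inequality for $V$}

On the square $(0,\pi_k)^2$ we consider the operator
\[
\Box:=\partial_r^2-h(r)\partial_r-\partial_s^2+h(s)\partial_s .
\]

\begin{proposition}\label{prop.wave}
In the sense of distributions $\Box V\leq0$ and $\Box\bar V=0$.
\end{proposition}

\begin{proof}
Let $\varphi\geq0$ be smooth with compact support in the square, and extend it by
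zero. We set
\[
\Phi(r,s):=\int_0^s\varphi(r,t)\,dt,\qquad
\Psi(r,s):=\int_r^\infty\varphi(t,s)\,dt ,
\]
so that $\Phi_s=\varphi=-\Psi_r$. The functions $\Phi(d_p,d_q)$ and
$\Psi(d_p,d_q)$ are non-negative and Lipschitz. The first has compact support in
$\{0<d_p<\pi_k\}$ and the second in $\{0<d_q<\pi_k\}$. We insert the first into
\eqref{laplace} for $p$ and the second into \eqref{laplace} for $q$. With all
functions evaluated at $(r,s)=(d_p,d_q)$ this gives
\begin{align*}
\int_M\bigl(\Phi_r+h(r)\Phi+\varphi\,\langle\nabla d_p,\nabla d_q\rangle\bigr)\,dv
&\geq0,\\
\int_M\bigl(\Psi_s+h(s)\Psi-\varphi\,\langle\nabla d_p,\nabla d_q\rangle\bigr)\,dv
&\geq0 .
\end{align*}
The angle drops out of the sum, and we get
\begin{equation}\label{sum}
\int_M\bigl(\Phi_r+h(r)\Phi+\Psi_s+h(s)\Psi\bigr)\,dv\geq0 .
\end{equation}

The formal adjoint of $\Box$ is given by
\[
\Box^*\varphi=\partial_r\bigl(\varphi_r+h(r)\varphi\bigr)
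-\partial_s\bigl(\varphi_s+h(s)\varphi\bigr).
\]
By the definition of $V$ and Fubini's theorem,
\begin{align*}
\iint V\,\Box^*\varphi\,dr\,ds
&=\int_M\int_{d_p}^\infty\int_0^{d_q}\Box^*\varphi\,ds\,dr\,dv\\
&=-\int_M\bigl(\Phi_r+h(r)\Phi+\Psi_s+h(s)\Psi\bigr)\,dv .
\end{align*}
This is non-positive by \eqref{sum}. On $\mM$ both applications of
\eqref{laplace} are equalities.
\end{proof}

\subsection{Propagation of signs}

We now work in the region
\[
T:=\{(r,s)\mid 0<r<s,\ r+s<\pi_k\}.
\]
By \eqref{hsum} the functions $h(r)-h(s)$ and $h(r)+h(s)$ are both positive on
$T$. This is the reason for the restrictions in Theorem~\ref{thm.area}.

\begin{proposition}\label{prop.sign}
Let $D$ be a locally Lipschitz function on $T$ with $\Box D\leq0$, and set
$U:=(D_r+D_s)_++(D_r-D_s)_+$. Assume that for each compact interval
$K\subset(0,\pi_k)$ there is a constant $C$ such that
\begin{equation}\label{initial}
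\int_K U(r,s)\,ds\leq Cr^n
\end{equation}
for almost all small $r$. Then $D_r+|D_s|\leq0$ almost everywhere in $T$.
\end{proposition}

\begin{proof}
Let $P:=D_r+D_s$ and $Q:=D_r-D_s$. As distributions,
\[
(\partial_r-\partial_s)P=(\partial_r+\partial_s)Q=D_{rr}-D_{ss}
\leq\frac{h(r)-h(s)}2\,P+\frac{h(r)+h(s)}2\,Q .
\]
The two coefficients are positive, so the right hand side is at most
\[
R:=\frac{h(r)-h(s)}2\,P_++\frac{h(r)+h(s)}2\,Q_+ ,
\]
which is non-negative and locally bounded. If $P^\ep$ and $R^\ep$ are
mollifications, then $(\partial_r-\partial_s)P^\ep\leq R^\ep$ and $R^\ep\geq0$.
Hence $(\partial_r-\partial_s)(P^\ep)_+\leq R^\ep$ almost everywhere. We let
$\ep\to0$ and argue in the same way for $Q$. The result is
\[
(\partial_r-\partial_s)P_+\leq R,\qquad(\partial_r+\partial_s)Q_+\leq R .
\]
Put $Z:=Q_+-P_+$. Then $|Z|\leq U$ and $2R=h(r)U+h(s)Z$. With the weight
$w:=1/(a(r)a(s))$ the sum of the last two inequalities becomes
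\begin{equation}\label{conservation}
\partial_r(wU)+\partial_s(wZ)\leq0 .
\end{equation}

Fix $(r_0,s_0)\in T$ and set $\zeta(r,s):=(r_0-r-|s-s_0|)_+$. Then
$\zeta_r+|\zeta_s|\leq0$ almost everywhere, so $U\zeta_r+Z\zeta_s\leq0$. For
$\eta\in C_c^\infty(0,\infty)$ with $\eta\geq0$, the Lipschitz function
$\eta(r)\zeta(r,s)$ has compact support in $T$. Testing \eqref{conservation} with
it gives
\[
\int_0^\infty\eta'(r)E(r)\,dr\geq0,\qquad\text{where}\quad
E(r):=\int w\,U\zeta\,ds .
\]
Thus $E$ agrees almost everywhere with a non-increasing function. On the support
of $\zeta$ the variable $s$ stays in $[s_0-r_0,s_0+r_0]\subset(0,\pi_k)$. So
\eqref{initial} gives $E(r)\leq C'r^n/a(r)$ for almost all small $r$, and this
tends to $0$ as $r\to0$. Since $E\geq0$, we conclude that $E=0$ almost
everywhere. Hence $U=0$ almost everywhere on $\{r>0,\ \zeta>0\}$, and these open
sets cover $T$.
\end{proof}

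%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Areas and unions}\label{sec.concl.area}

\begin{proof}[Proof of Theorem~\ref{thm.area}]
Let $D:=V-\bar V$. Proposition~\ref{prop.wave} gives $\Box D\leq0$, and we have to
verify \eqref{initial}. If $s<\ell-r$, then $\bar V_r=a(r)\geq V_r$. If
$s>\ell+r$, then $V$ and $\bar V$ both vanish. For the other values of $s$, which
fill an interval of length at most $2r$, we use $D_r\leq V_r\leq a(r)$. As
$U\leq2(D_r)_++2|D_s|$, it follows from \eqref{derivatives} that
\[
\int_K U(r,s)\,ds\leq 4r\,a(r)+4b(r)\leq Cr^n .
\]
Proposition~\ref{prop.sign} now gives $D_r+|D_s|\leq0$ almost everywhere in $T$.
By \eqref{derivatives} this is \eqref{area2}, and it implies \eqref{area1} almost
everywhere.

In polar coordinates $A(r,s)$ is the integral of $j(r,v)$ over those $v$ for
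which $r<\cut(v)$ and $d_q(\exp_p(rv))>s$. For fixed $v$ both conditions are open
in $(r,s)$, so $A$ is lower semicontinuous by Fatou's lemma. The function
$\bar A$ is continuous. Hence \eqref{area1} holds at all the points stated in the
theorem.
\end{proof}

\begin{corollary}\label{cor.union}
For all $r,s\in(0,\pi_k)$ we have
\[
\vol\bigl(B(p,r)\cup B(q,s)\bigr)\leq\vol\bigl(B(\bar p,r)\cup B(\bar q,s)\bigr).
\]
For almost all $(r,s)$ with $r+s<\pi_k$, the area of
\[
\bigl(S(p,r)\setminus B(q,s)\bigr)\cup\bigl(S(q,s)\setminus B(p,r)\bigr)
\]
is at most the area of the boundary of $B(\bar p,r)\cup B(\bar q,s)$.
\end{corollary}

\begin{proof}
The volume is $\vol B(q,s)+V(r,s)\leq b(s)+\bar V(r,s)$. For the area we may
assume $r<s$, by symmetry. For almost all $(r,s)$ it equals
$\area S(q,s)+A-A^*$, and by \eqref{area2} this is at most
$a(s)+\bar A-\bar A^*$.
\end{proof}

\begin{remark}
These inequalities are not formal consequences of the curvature-dimension
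condition. The plane with the maximum norm satisfies $CD(0,2)$, see the last
section of \cite{Vi}. Normalize Lebesgue measure so that the unit ball has area
$\pi$. Two unit balls with centers $0$ and $(t,t)$ are at distance $t$, and their
difference has area $\pi(t-t^2/4)$. The Euclidean value is $2t+o(t)$. In
Proposition~\ref{prop.wave} it is the symmetry of
$\langle\nabla d_p,\nabla d_q\rangle$ which is lost.
\end{remark}

\subsection{Characterization of the curvature bounds}

\begin{proof}[Proof of Theorem~\ref{thm.char}]
The two ``if'' statements are Theorem~\ref{thm.vol} and the result of Grove and
Petersen quoted in the introduction.

Assume that \eqref{cheese} holds for $N=1$. We use nearly tangent balls, as in
\cite{CH11}. Let $e\in T_xM$ be a unit vector, let $\delta>0$ be small, and set
$p:=\exp_x(-\delta e)$ and $q:=\exp_x(-2\delta e)$. With $\tau:=\delta-d_p$ and
$u:=d_p+\delta-d_q\geq0$ we have
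\[
B(p,\delta)\setminus B(q,2\delta-\ep)=\{0<\tau\leq\ep-u\}.
\]
As $\ep\to0$ these sets shrink to $x$, which is the only point where $\tau=u=0$.
Near $x$ the function $u$ is smooth and vanishes along the geodesic through $q$,
$p$ and $x$. Let $R_e$ be the Jacobi operator on $e^\perp$. On this space the
Hessian at $x$ of the distance from $\exp_x(-te)$ is
$t^{-1}\Id-\frac t3R_e+O(t^2)$. So the Hessian of $u$ on $e^\perp$ is
\[
H=\frac1{2\delta}\Bigl(\Id+\frac23\delta^2R_e+O(\delta^3)\Bigr),
\]
which is positive definite. For fixed $\delta$ and $\ep\to0$ we obtain
\[
V(\delta,2\delta-\ep)
=(1+o(1))\int_{e^\perp}\Bigl(\ep-\frac12H(y,y)\Bigr)_+dy
=(c_n+o(1))\frac{\ep^{(n+1)/2}}{\sqrt{\det H}}
\]
with a constant $c_n>0$. The same formula holds in $\mM$, so
$\det H\geq\det\bar H$. The terms of order $\delta^2$ give
$\Ric(e,e)\geq(n-1)k$.

Next assume that orthonormal vectors $e_1,e_2\in T_pM$ span a plane of curvature
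$\kappa<k$. For small $\delta$ set $q_\pm:=\exp_p(\pm\delta e_1)$, and let $s$ be
the hypotenuse of the right triangle in $\mM$ with both legs equal to $\delta$.
By \eqref{cosines} every $\bar y\in\mM$ satisfies
\[
\tfrac12\md\bigl(d(\bar y,\bar q_+)\bigr)+\tfrac12\md\bigl(d(\bar y,\bar q_-)\bigr)
=\md(\delta)+\sn'(\delta)\md\bigl(d(\bar y,\bar p)\bigr).
\]
The right hand side equals $\md(s)$ if $d(\bar y,\bar p)=\delta$, and it is
smaller on $B(\bar p,\delta)$. So the balls $B(\bar q_\pm,s)$ cover
$B(\bar p,\delta)$. In $M$ we use the standard expansion
\begin{equation}\label{distance}
d(\exp_pX,\exp_pY)^2=|X-Y|^2-\tfrac13\langle R(X,Y)Y,X\rangle
+O\bigl((|X|+|Y|)^5\bigr).
\end{equation}
For $y:=\exp_p(\delta e_2)$ it gives
$d(y,q_\pm)^2=s^2+\frac13(k-\kappa)\delta^4+O(\delta^5)>s^2$. Hence the points of
$B(p,\delta)$ near $y$ lie in neither of the balls $B(q_\pm,s)$. The left hand
side of \eqref{cheese} is positive and the right hand side is zero.
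\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Topological applications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Anderson \cite{An} showed that, under a Ricci bound, a short loop of large order
in the fundamental group forces the volume to be small. He counts translates in
the universal cover and places all of them in one large ball. If we use
Theorem~\ref{thm.vol} in this last step, then the estimate becomes optimal for
loops of infinite order.

For $k\leq0$ let $C_\ell$ be the quotient of $\mM$ by the translation of length
$\ell$ along a geodesic through $\bar p$. We denote the image of $\bar p$ by $o$.

\begin{corollary}\label{cor.loop}
Assume $\Ric\geq(n-1)k$, and let $\gamma$ be a loop at $p$ of length at most
$\ell<\pi_k$. If $\gamma$ has order at least $N$ in $\pi_1(M,p)$, then for all
$r\in(0,\pi_k)$
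\[
\vol B(p,r)\leq\frac1N\,b(r)+\frac{N-1}N\,\bar V(r,r).
\]
If $k\leq0$ and $\gamma$ has infinite order, then for all $r>0$
\[
\vol B(p,r)\leq\vol B^{C_\ell}(o,r).
\]
\end{corollary}

\begin{proof}
Let $p_0$ be a lift of $p$ to the universal cover. Set $p_i:=\gamma^ip_0$ and
$B_i:=B(p_i,r)$, so that $d(p_i,p_{i-1})\leq\ell$. Each point of $B(p,r)$ has a
lift $x\in B_0$, and then $x,\gamma x,\dots,\gamma^{N-1}x$ are $N$ different lifts
in $B_0\cup\dots\cup B_{N-1}$. Theorem~\ref{thm.vol} gives
\[
N\vol B(p,r)\leq\vol B_0+\sum_{i=1}^{N-1}\vol(B_i\setminus B_{i-1})
\leq b(r)+(N-1)\bar V(r,r).
\]
For a loop of infinite order we let $N\to\infty$ and get
$\vol B(p,r)\leq\bar V(r,r)$.

It remains to identify this number. The Dirichlet domain of $C_\ell$ at $\bar p$
is the slab between the bisectors of $\bar p$ and its two neighboring translates.
The ball $B(\bar p,r)$ protrudes from this slab by two disjoint congruent caps.
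The intersection $B(\bar p,r)\cap B(\bar q,r)$ also consists of two such caps.
Hence $\bar V(r,r)=\vol B^{C_\ell}(o,r)$.
\end{proof}

\begin{example}
Let $n=3$ and $\Ric\geq0$. If there is a loop of infinite order and of length
$\ell\leq2r$ at $p$, then
\[
\vol B(p,r)\leq\pi\ell\Bigl(r^2-\frac{\ell^2}{12}\Bigr).
\]
Equality holds on the product of $\mR^2$ with a circle of length $\ell$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The union of three balls}\label{app.three}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proposition}
Assume that $\Ric=(n-1)k\,g$ and that $g$ does not have constant curvature. Then
for all small $\ep>0$ there are points $p_0,p_1,p_2\in M$ and
$\bar p_0,\bar p_1,\bar p_2\in\mM$ with the same mutual distances such that
\[
\vol\bigcup_iB(p_i,\ep)>\vol\bigcup_iB(\bar p_i,\ep).
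\]
\end{proposition}

Such metrics exist for all $n\geq4$ and all $k$. One can take a suitably scaled
product of two spheres or of two hyperbolic spaces, or the product of the
Eguchi--Hanson metric with $\mR^{n-4}$.

\begin{proof}
At every point the average of the sectional curvatures is $k$. So there are a
point $p_0$ and an orthonormal basis $e_1,\dots,e_n$ of $T_{p_0}M$ with
$w:=\sec(e_1,e_2)-k<0$. We set
\[
W(x,y):=\langle R(x,y)y,x\rangle-k\,|x\wedge y|^2 .
\]
Then $W(e_1,e_2)=w$, and $\sum_iW(e_i,y)=0$ for all $y$.

We use normal coordinates around $p_0$ and $\bar p_0$, and rescale all lengths by
$1/\ep$. On bounded subsets of $\mR^n$ the two volume densities are both
$1-\frac{\ep^2}6(n-1)k|x|^2+O(\ep^3)$. By \eqref{distance} the rescaled distances
satisfy
\[
d(x,y)^2=\bar d(x,y)^2-\frac{\ep^2}3W(x,y)+O(\ep^3).
\]
In $M$ we take the centers $0,e_1,e_2$. In $\mM$ we take $0$, $e_1$ and the unit
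vector $\bar e_2$ near $e_2$ in the $(e_1,e_2)$-plane for which
$\bar d(e_1,\bar e_2)=d(e_1,e_2)$. It satisfies
$\bar e_2=e_2+\frac{w\ep^2}6e_1+O(\ep^3)$. The mutual distances now agree. The
squared distances $f_i$ and $\bar f_i$ from the centers are related by
$f_i=\bar f_i-\frac{\ep^2}3\psi_i+O(\ep^3)$, where
\[
\psi_0=0,\qquad\psi_1=W(x,e_1),\qquad\psi_2=W(x,e_2)-wx_1 .
\]

Let $B_0,B_1,B_2$ be the Euclidean unit balls around $0,e_1,e_2$, and let
$\Sigma_i$ be the part of $\partial B_i$ outside the two other balls. The three
spheres meet pairwise transversally. Away from a neighborhood of their
intersections, which can be taken of volume $O(\ep^4)$, the two unions differ by
a normal displacement of size $\frac{\ep^2}6\psi_i+O(\ep^3)$ along $\Sigma_i$. The
difference of the rescaled volumes is therefore
\begin{equation}\label{difference}
\frac{\ep^2}6\Bigl(\int_{\Sigma_1}\psi_1+\int_{\Sigma_2}\psi_2\Bigr)+o(\ep^2).
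\end{equation}

Write $x=(x_1,x_2,z)$ with $z\in\mR^{n-2}$. The sets $\Sigma_i$ are invariant
under the action of $O(n-2)$ on $z$, so we may replace $\psi_i$ by its average
over this group. As the traces of $W$ vanish, this average is
$w\langle X_i,x-e_i\rangle$, where
\[
X_1:=\Bigl(0,\;x_2,\;-\frac z{n-2}\Bigr),\qquad
X_2:=\Bigl(x_1-1,\;0,\;-\frac z{n-2}\Bigr).
\]
Both fields are divergence free, and $x-e_i$ is the outer unit normal of
$\Sigma_i$. We apply the divergence theorem to $X_i$ on the set of points of $B_i$
whose nearest center is $e_i$. This set is bounded by $\Sigma_i$, by a piece of
the hyperplane $\{x_i=\frac12\}$, and by
\[
\Gamma:=\{x\in B_1\mid x_1=x_2\geq\tfrac12\}.
\]
The field $X_i$ is tangent to $\{x_i=\frac12\}$. The outward normal components on
$\Gamma$ are $x_1/\sqrt2$ for $X_1$ and $(x_1-1)/\sqrt2$ for $X_2$. Thus
\eqref{difference} equals
\[
-\frac{w\ep^2}{6\sqrt2}\int_\Gamma(2x_1-1)+o(\ep^2).
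\]
The integral is positive and $w<0$, which proves the proposition.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
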